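# Maximal sets of reals, transcendence bases, and the axiom of choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative to a Vopěnka cardinal, we construct a model of ZF + DC in which ℝ cannot be well-ordered, although Zorn's lemma holds for every partial order on ℝ. In this model every hypergraph on ℝ has a maximal independent set, every partition of ℝ has a selector, and every field of size at most continuum has a transcendence basis. In contrast, we prove in ZF that "every field has a transcendence basis over its prime field" is equivalent to the axiom of choice. We also show that ℝ has a transcendence basis in the Cohen–Halpern–Lévy model.

## 1. Introduction

### Known results

Fatalini and Schindler [FS] showed that, after adding finitely many mutually generic Cohen reals, ℝ has transcendence degree continuum over the field generated by the reals that come from proper subsets of those generics. Schilhan [S2] extended this to all forcings that add reals.

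These results belong to a program going back to Pincus and Prikry [PP]. Many objects are built from a well-ordering of ℝ, and one asks whether their existence gives a well-ordering back. Negative answers are known for Hamel bases [BSWY, KS], transcendence bases [HS, LZ], two-point sets [BS], and partitions of ℝ³ into unit circles [F].

The strongest general result I know is Schilhan's [S1]. It is consistent that ℝ is not well-orderable while every *projective* hypergraph on ℝ has a maximal independent set. From an inaccessible cardinal, "projective" can be replaced by "in L(ℝ)". This does not cover hypergraphs defined from the maximal sets themselves.

On the global side, Blass [B] proved that the existence of bases in all vector spaces implies the axiom of choice (AC). This was recently proved for vector spaces over any one fixed field [FF]. I know that paper only through its statement of results, and nothing from it is used here.

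### New results

The first theorem removes all definability restrictions from the program. Given a cardinal λ, call a set *small* if it is well-orderable of size less than λ. Let 𝒮 be the family of small sets of reals.

**Theorem 1.** If ZFC with a Vopěnka cardinal is consistent, then there is a model of ZF with a regular uncountable cardinal λ in which the following hold.

**(a)** ℝ cannot be well-ordered. Every ordinal below λ injects into ℝ, there is no surjection from ℝ onto λ, and DC_μ holds for all μ < λ.

**(b)** *(Construction principle.)* Let Q ⊆ 𝒮 contain ∅ and be closed under unions of increasing sequences of length less than λ. Let (D_r : r ∈ ℝ) be cofinal subsets of (Q, ⊆). Then some directed F ⊆ Q meets every D_r.

**(c)** Every nonempty family of finite character of subsets of ℝ has a maximal member. In particular:

- every hypergraph on ℝ with finite edges has a maximal independent set;
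- Zorn's lemma holds for every partial order on a set of reals;
- every partition of ℝ has a selector;
- every vector space of size at most continuum has a basis;
- every field of size at most continuum has a transcendence basis over each of its subfields.

**(d)** There are Bernstein sets, two-point sets, and partitions of ℝ³ into unit circles.

In ZFC with λ = 2^{ℵ₀} regular, (b) is the usual transfinite construction, which meets continuum many requirements one at a time. So the outcomes of all such constructions can exist together without a well-ordering of ℝ.

Theorem 1 uses a stronger hypothesis than the results above. Some large cardinal hypothesis is necessary: (a) and (b) imply that 0^# exists (Proposition 10). I do not know whether one is needed for (c) together with the failure of a well-ordering of ℝ.

Without the bound on the size of the field, the situation is the opposite.

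**Theorem 2 (ZF).** Let k be any field. Then AC holds if and only if every field extension of k has a transcendence basis over k. In particular, AC is equivalent to the statement that every field has a transcendence basis over its prime field.

If the base field may vary, Blass's argument adapts easily. The content of Theorem 2 is that k is fixed, for example k = ℚ.

Finally, we return to the fields studied in [FS].

**Theorem 3.** ℝ has a transcendence basis over ℚ in the Cohen–Halpern–Lévy model. In the variant of that model built from Jensen reals in [KS], it has a Δ¹₃ transcendence basis.

The proofs of the three theorems are independent of one another.

## 2. Proof of Theorem 1

The usual way to avoid adding a well-ordering is to amalgamate partial solutions. That is not possible for an arbitrary hypergraph. We use Vopěnka's principle instead, to embed one partial solution into another.

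An inaccessible λ is a *Vopěnka cardinal* if, for every sequence (𝔄_α : α < λ) of structures in V_λ in a common language of size less than λ, there are α ≠ β and an elementary embedding 𝔄_α → 𝔄_β. Almost huge cardinals are Vopěnka [K, §24]. Fix such a λ in a model V of ZFC.

We identify ℝ with 𝒫(ω), and we code tuples of reals, circles and similar objects by reals.

### 2.1 The ground model

Let W = V[G], where G is generic for the Cohen forcing Fn(λ × ω, 2). In W, λ is regular and 2^{ℵ₀} = λ.

Let M be the class of sets that are hereditarily definable in W from a sequence of ordinals of length less than λ. As in Solovay's construction [So], M is a transitive model of ZF. Moreover, every sequence in W of fewer than λ elements of M belongs to M, since the defining parameters can be concatenated. So M and W have the same ℝ and the same 𝒮.

**Lemma 4.** Let (S_α : α < λ) ∈ M be a sequence of nonempty subsets of 𝒮. Then there are α ≠ β, a ∈ S_α and b ∈ S_β with a ⊆ b.

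*Proof.* Suppose not. Write S_α = {a : W ⊨ φ(α, a, z)}, where z is a sequence of fewer than λ ordinals. Take a nice name ż for z and a condition r forcing that φ(·, ·, ż) defines a counterexample. By the ccc there is a small c ⊆ λ in V such that every permutation of λ fixing c pointwise fixes r and ż.

Work in V. Every nice name for a real has the form τ^e. Here τ is a nice Fn(ω × ω, 2)-name for a real, e : ω → λ is injective, and τ^e is obtained from τ by renaming coordinate n as e(n). For a set Y of such pairs (τ, e), let ȧ(Y) be the canonical name for the set of the reals τ^e with (τ, e) ∈ Y.

For each α < λ there is a small set Y_α such that

r ⊩ φ(α, ȧ(Y_α), ż).

Indeed, the maximal principle gives a name for a member of S_α. This member is forced to be nonempty, because the sequence is a counterexample. By the ccc its size is bounded by a fixed cardinal below λ, so we can choose names for an enumeration of it.

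Let d_α be the union of c and the ranges of all e occurring in Y_α. Let 𝔄_α be the structure with universe d_α ⊔ Y_α and with:

- a predicate for d_α, and a constant for each element of c;
- for each τ, a predicate for the pairs in Y_α whose first coordinate is τ;
- for each n, the relation {((τ, e), e(n)) : (τ, e) ∈ Y_α}.

The language has size at most |c| + 2^{ℵ₀}, which is less than λ in V. So there are α ≠ β and an embedding j : 𝔄_α → 𝔄_β. It maps d_α injectively into d_β, fixes c pointwise, and satisfies j(τ, e) = (τ, j ∘ e).

Extend j↾d_α to a permutation π of λ. Then π fixes r and ż, and π(ȧ(Y_α)) = ȧ(j[Y_α]). Hence r forces both φ(α, ȧ(j[Y_α]), ż) and φ(β, ȧ(Y_β), ż). Since j[Y_α] ⊆ Y_β, this contradicts the choice of r. ∎

### 2.2 The iteration

Work in M. We define an iteration along a well-founded set of *nodes*. It adds λ generic solutions to every instance of (b), including instances that depend on earlier solutions. Adding many copies in order to keep an iteration symmetric is in the spirit of Pincus [P].

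A node will be a triple i = (s_i, T_i, ξ_i), where s_i is a set of earlier nodes. A set s of nodes is *closed* if s_i ⊆ s for all i ∈ s. For a set p of pairs (node, real), write

p(i) = {x : (i, x) ∈ p}, and p↾s = p ∩ (s × ℝ).

For closed s, put

P_s = {p ⊆ s × ℝ : p is small, and (p↾s_i, p(i)) ∈ T_i for all i ∈ s}.

A *rule* over a small closed set s is a set T ⊆ P_s × 𝒮 such that:

- **(R1)** (p, ∅) ∈ T for all p ∈ P_s;
- **(R2)** if (p, q) ∈ T and p ⊆ p′ ∈ P_s, then (p′, q) ∈ T;
- **(R3)** T is closed under coordinatewise unions of nonempty increasing sequences of length less than λ.

Let I₀ = ∅. Let I_{γ+1} consist of all triples (s, T, ξ) such that s ⊆ I_γ is small and closed, T is a rule over s, and ξ < λ. Take unions at limit stages. The sets I_γ increase. Put I = I_λ and P = P_I, ordered by reverse inclusion.

The relation "j ∈ s_i" is transitive and well-founded. Since λ is regular, every small subset of I lies in a small closed set. For the same reason, (s, T, ξ) ∈ I whenever s ⊆ I is small and closed, T is a rule over s, and ξ < λ.

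Induction on nodes and (R1) give ∅ ∈ P. If p ∈ P and s is closed, then p↾s ∈ P_s. By (R3) and the closure of M under short sequences, P is <λ-closed in W.

**Lemma 5.** If s is closed, p ∈ P, and p↾s ⊆ p′ ∈ P_s, then p ∪ p′ ∈ P. In particular P_s ⊆ P.

*Proof.* Let r = p ∪ p′. We show by induction on i that (r↾s_i, r(i)) ∈ T_i. For i ∈ s this holds because r↾s = p′. For i ∉ s we have r(i) = p(i). By the induction hypothesis r↾s_i ∈ P_{s_i}, and it contains p↾s_i. Now apply (R2). ∎

For a permutation σ of I, put

σp = {(σi, x) : (i, x) ∈ p}, and σT = {(σp, q) : (p, q) ∈ T}.

Let Γ be the group of permutations σ of I such that s_{σi} = σ[s_i] and T_{σi} = σT_i for all i. It acts on P by automorphisms.

**Lemma 6.** If s ⊆ u are small and closed, then some σ ∈ Γ fixes s pointwise and satisfies σ[u] ∩ u = s.

*Proof.* Choose δ < λ above all ξ_i with i ∈ u. For each pair (t, T), let π_{t,T} be the permutation of λ that exchanges ξ with δ + ξ whenever (t, T, ξ) ∈ u ∖ s, and fixes all other ordinals. Define recursively

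σ(t, T, ξ) = (σ[t], σT, π_{t,T}(ξ)).

Suppose σ permutes I_γ. For small closed t ⊆ I_γ, it then maps P_t onto P_{σ[t]}, and it maps the rules over t onto the rules over σ[t]. Hence it permutes I_{γ+1}. By induction, σ ∈ Γ. Also by induction, σ fixes s pointwise.

Let i ∈ u ∖ s, and let j be minimal in (s_i ∪ {i}) ∖ s. Then s_j ⊆ s, so σj = (s_j, T_j, δ + ξ_j) ∉ u. Since σj ∈ s_{σi} ∪ {σi} and u is closed, σi ∉ u. ∎

### 2.3 The model

A small closed set s *supports* a P-name if every σ ∈ Γ that fixes s pointwise fixes the name. These pointwise stabilizers generate a normal filter of subgroups of Γ.

Let H be P-generic over W. Let N consist of the interpretations by H of the hereditarily supported names in M. The symmetric extension theorem [J1, Chapter 5], whose proof does not need choice in the ground model, gives

M ⊆ N ⊆ W[H], and N ⊨ ZF.

Below, ⊩ denotes forcing with P over M. We apply it only to bounded formulas, and we omit checks on elements of M.

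Since P is <λ-closed in W, the model W[H] has the same ℝ and 𝒮 as W. In W[H], λ is regular and |ℝ| = λ.

The model N is closed under sequences of length less than λ in W[H]. To see this, choose a name and a support for each term of such a sequence. The sequence of these choices lies in W, hence in M. The union of the supports then supports the canonical name for the sequence.

As W[H] satisfies AC, it follows that N satisfies DC_μ for all μ < λ. It also follows that, in N, every ordinal below λ injects into ℝ.

**Lemma 7.** If s supports all names in a statement ψ and p ⊩ ψ, then p↾s ⊩ ψ.

*Proof.* Otherwise some p′ ⊇ p↾s forces ¬ψ. Choose a small closed u ⊇ s with p, p′ ∈ P_u, and take σ from Lemma 6. Then σp ⊩ ψ, and (σp)↾u = p↾s ⊆ p′. By Lemma 5, σp ∪ p′ is a condition. It forces both ψ and ¬ψ, a contradiction. ∎

**Lemma 8.** In N there is no surjection from ℝ onto λ, and ℝ cannot be well-ordered.

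*Proof.* Suppose f ∈ N is such a surjection. Take a name ḟ for it with support s, enlarging s so that some p₀ ∈ H ∩ P_s forces that ḟ is a function. In M define

Z_α = {(p, x) ∈ P_s × ℝ : p ⊇ p₀ and p ⊩ ḟ(x) = α}.

Each Z_α is nonempty, by Lemma 7.

Since s is small, M contains an injection h : (s × ℝ) ⊔ ℝ → ℝ. Apply Lemma 4 to the sets

S_α = {h[p ⊔ {x}] : (p, x) ∈ Z_α}.

We obtain α ≠ β, (p, x) ∈ Z_α and (p′, x′) ∈ Z_β with p ⊆ p′ and x = x′. Then p′ forces both ḟ(x) = α and ḟ(x) = β, which is impossible.

Since |ℝ| = λ in W[H], a well-ordering of ℝ in N would have length at least λ. It would therefore give a surjection onto λ. ∎

This proves (a).

**Lemma 9.** N satisfies (b).

*Proof.* Let Q and D = (D_r : r ∈ ℝ) be as in (b). Take names Q̇ and Ḋ for them with a common support s, enlarging s so that some p₀ ∈ H ∩ P_s forces the hypotheses of (b). In M define

T = {(p, q) ∈ P_s × 𝒮 : either q = ∅, or p ⊇ p₀ and p ⊩ q ∈ Q̇}.

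Conditions (R1) and (R2) are clear. For (R3), consider an increasing sequence (p_η, q_η) in T with some q_η ≠ ∅. The union of the p_η lies in P_s, contains p₀, and forces every q_η into Q̇. So it forces the union of the q_η into Q̇. Thus T is a rule, and i = (s, T, 0) is a node outside s.

Put F = {p(i) : p ∈ H}. Its canonical name is supported by s ∪ {i}, so F ∈ N. It is directed because H is a filter. It is contained in Q by the definition of T.

Fix r ∈ ℝ and a condition p ⊇ p₀. Since p ⊩ p(i) ∈ Q̇, there are p′ ⊇ p and a small q ⊇ p(i) with p′ ⊩ q ∈ Ḋ_r. By Lemma 7, p′↾s forces this too. Therefore

p″ = (p′↾s) ∪ ({i} × q)

belongs to P_{s∪{i}}, and it contains p↾(s ∪ {i}). By Lemma 5, p ∪ p″ is a condition. Its i-th coordinate is q, and it forces q ∈ Ḋ_r. By genericity, F meets D_r. ∎

*Proof of (c).* Let 𝓕 be a nonempty family of finite character. Put Q = 𝓕 ∩ 𝒮 and

D_x = {q ∈ Q : x ∈ q or q ∪ {x} ∉ 𝓕}.

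Each D_x is cofinal in Q. Take F from (b). Then ⋃F ∈ 𝓕 because F is directed, and ⋃F is maximal because F meets every D_x.

For the listed consequences, let 𝓕 be the family of independent sets, chains, partial selectors, linearly independent sets, or algebraically independent sets. For Zorn's lemma, note that an upper bound of a maximal chain is a maximal element. ∎

*Proof of (d).* Apply (b) with the following data.

| Members of Q | Requirements |
|---|---|
| small partial functions ℝ → 2 | take both values on a given perfect set |
| small planar sets with no three collinear points | meet a given line twice |
| small families of disjoint unit circles in ℝ³ | cover a given point |

The successor steps in the classical constructions of Bernstein, Mazurkiewicz, and Conway and Croft [CC] show in ZFC that a partial solution of size less than 2^{ℵ₀} can be finitely extended to meet any one requirement. Apply this in W, which has the same small sets of reals as N. It shows that the requirements are cofinal. In each case ⋃F is the desired object. ∎

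This completes the proof of Theorem 1.

Clause (c) cannot be extended to subsets of λ × ℝ. A maximal partial injection from λ to ℝ would be total or surjective, and both cases contradict (a).

### 2.4 Large cardinals are needed

**Proposition 10 (ZF).** If (a) and (b) hold for a regular uncountable λ, then 0^# exists.

*Proof.* By (a), a union of fewer than λ small sets is small. Call a sequence (S_α : α < λ) of nonempty subsets of 𝒮 ∖ {∅} *rigid* if, whenever a ∈ S_α, b ∈ S_β and a ⊆ b, we have α = β and a = b.

There is no rigid sequence. Given one, let Q consist of the small q ⊆ ℝ × ℝ such that each nonempty section q_x belongs to some S_α, with different x giving different α. Rigidity makes Q closed under increasing unions of length less than λ. The sets D_x = {q ∈ Q : q_x ≠ ∅} are cofinal. So (b) yields an injection ℝ → λ, contradicting (a).

Suppose λ = κ⁺. Fix a set of κ reals, and let S_α consist of its well-orderings of type κ + α. This sequence is rigid. Hence λ is a regular limit cardinal, and there are λ infinite cardinals κ < λ.

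For each such κ, let S_κ consist of the coded elementary diagrams of the copies of (L_{κ⁺}, ∈, κ) whose universe is a set of reals. This sequence is not rigid. So for some κ and κ′ there is an elementary embedding j : L_{κ⁺} → L_{κ′⁺} other than the identity.

Kunen's theorem says that 0^# exists if there is an elementary embedding L_α → L_β with critical point below |α| [J2, Chapter 18]. Apply it in the ZFC model L[j]. ∎

## 3. Proof of Theorem 2

We work in ZF. That AC gives transcendence bases is Steinitz's theorem. For the converse, assume that every extension of k has a transcendence basis over k.

We prove the axiom of multiple choice (MC): for every family of nonempty sets, some function assigns to each member a nonempty finite subset of it. In ZF, MC implies AC [J1, Theorem 9.1].

Let B be a transcendence basis of K over k. By the exchange property, each z ∈ K has a least finite set supp(z) ⊆ B such that z is algebraic over k(supp(z)). Thus z is algebraic over k(B ∖ {b}) exactly when b ∉ supp(z). These facts need no choice.

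**Lemma 11.** For every set Y there is a map A ↦ A* on 𝒫(Y) such that A △ A* is finite, and such that A₁* = A₂* whenever A₁ △ A₂ is finite.

The idea is to adjoin formal infinite products ∏_{y∈A}(t − v_y). A transcendence basis turns them into algebraic functions of t, which have only finitely many zeros and poles.

*Proof.* Let κ be a nonzero ordinal that is not a surjective image of [Y]^{<ω} × ω. Let K₀ be the rational function field over k in indeterminates v_y (y ∈ Y) and t_ξ (ξ < κ).

*Step 1: the field.* Let Λ = ⨁_{ξ<κ} ℤ^Y. Let Λ₀ be the subgroup freely generated by the unit vectors e_{ξ,y}. Define χ : Λ₀ → K₀^× by χ(e_{ξ,y}) = t_ξ − v_y. Using χ, form the ring

R = K₀ ⊗_{K₀[Λ₀]} K₀[Λ].

The group Λ/Λ₀ is torsion-free. So if Λ₀ ⊆ Λ′ ⊆ Λ and Λ′/Λ₀ is finitely generated, then Λ′ = Λ₀ ⊕ ℤⁿ for some n. In that case K₀ ⊗_{K₀[Λ₀]} K₀[Λ′] is a Laurent polynomial ring over K₀. The ring R is the direct limit of these domains, so it is a domain.

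Let K be its fraction field. For each ξ we have a homomorphism χ_ξ : ℤ^Y → K^× that sends the y-th unit vector to t_ξ − v_y.

*Step 2: a free variable.* Let B be a transcendence basis of K over k, and put B₀ = ⋃_y supp(v_y). For finite D ⊆ Y, let

Z_D = {ξ < κ : supp(t_ξ) ⊆ ⋃_{y∈D} supp(v_y)}.

Each Z_D is finite, because the t_ξ are algebraically independent. If these sets covered κ, their increasing enumerations would give a surjection [Y]^{<ω} × ω → κ. So there are ξ and b with b ∈ supp(t_ξ) ∖ B₀.

Put t = t_ξ, and let L be the field of elements of K that are algebraic over k(B ∖ {b}). Then every v_y lies in L, the element t is transcendental over L, and K is algebraic over L(t).

*Step 3: orders of vanishing.* For z ∈ K^× and y ∈ Y, define

ν_y(z) = ord_{t−v_y}(N_{E/L(t)}(z)) / [E : L(t)],

where E ⊆ K is any finite extension of L(t) containing z. By transitivity of the norm, this does not depend on E. So ν_y : K^× → ℚ is a homomorphism. For fixed z, it vanishes for all but finitely many y. Also ν_y(χ_ξ(m)) = m(y) for every finitely supported m ∈ ℤ^Y.

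For A ⊆ Y, put

ρ_A(y) = 1_A(y) − ν_y(χ_ξ(1_A)).

Then ρ_A agrees with 1_A outside a finite set, and a finite change of A does not change ρ_A. Set A* = {y : ρ_A(y) = 1}. ∎

A *hitting set* of a family is a set that meets each of its members.

**Lemma 12.** For each m < ω, a family of finite sets has only finitely many inclusion-minimal hitting sets of size at most m.

*Proof.* Use induction on m. The claim is trivial if m = 0 or the family is empty. Otherwise fix a member U. A minimal hitting set Z contains some u ∈ U. Then Z ∖ {u} is a minimal hitting set for the members that omit u. Since U is finite, the induction hypothesis finishes the proof. ∎

*Proof of MC.* Let (X_i : i ∈ J) be nonempty sets, which we may assume are pairwise disjoint. Treat the elements of X = ⋃X_i as indeterminates. Following Blass [B], consider the field

F = k(x/y : x and y lie in the same X_i) ⊆ k(X).

Let B be a transcendence basis of F over k.

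For b ∈ B, write x ∼_b y if x and y lie in the same X_i and x/y is algebraic over k(B ∖ {b}). This is an equivalence relation on X. Let Y be the set of pairs (b, C) with C a ∼_b-class, and apply Lemma 11 to Y. For x ∈ X put

A_x = {(b, [x]_b) : b ∈ B}.

Let T(x) ⊆ B be the finite set of first coordinates of members of A_x △ A_x*.

If x, y ∈ X_i, then [x]_b = [y]_b for all b ∉ supp(x/y). Hence A_x* = A_y*. So for b ∉ T(x) ∪ T(y), the sets A_x and A_y have the same section at b. This means that

supp(x/y) ⊆ T(x) ∪ T(y).  (1)

For x ∈ X_i, let U(x) be the finite set consisting of x and all variables from X_i that occur in the reduced form of some member of T(x).

**Claim.** If x, y ∈ X_i, then U(x) ∩ U(y) ≠ ∅.

Suppose the two sets are disjoint, and let w be a new indeterminate. Let σ be the automorphism of k(X, w) over k(w) that multiplies each variable in U(x) by w and fixes the other variables.

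The members of T(y) involve no variable from U(x), so σ fixes them. On the members of T(x), σ acts as if all variables of X_i were multiplied by w. That operation fixes F pointwise, so σ fixes these members too.

By (1), x/y is therefore a root of a nonzero polynomial whose coefficients are fixed by σ. But the elements σⁿ(x/y) = wⁿx/y are all distinct. This contradiction proves the claim.

By the claim, the family {U(x) : x ∈ X_i} has a finite hitting set, namely any one of its members. By Lemma 12, it has only finitely many hitting sets of the least possible size. Their union is a nonempty finite subset of X_i, defined uniformly in i. This proves MC, and with it Theorem 2. ∎

**Remark.** The derivation of MC also works in set theory with atoms, and there it is optimal. Under MC every field K ⊇ k is a well-ordered union of finite sets Z_α [L]. The coefficients of the polynomials ∏_{z∈Z_α}(T − z) form a well-orderable set over which K is algebraic. A transcendence basis can be extracted from this set. So with atoms, for each k, the existence of transcendence bases over k is equivalent to MC.

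## 4. Proof of Theorem 3

Let (G_i : i ∈ c) be generic over a model V of ZFC for a finite product ∏_{i∈c} P_i. For a ⊆ c, write P_a and G_a for the restrictions to a. Put K_a = ℝ ∩ V[G_a], and let F_a be the field generated by the K_b with b ⊊ a. In particular F_∅ = ℚ.

The papers [FS, S2] compute the transcendence degree of K_a over F_a. We show that these extensions are independent of one another. The device of replacing one generic by a filter in the ground model appears, for two factors, in [HS, Claim 6].

**Lemma 13.** Suppose P_a is ccc and the reals of V are nonmeager in V[G_a]. If a tuple z from K_a is algebraically independent over F_a, then it is algebraically independent over the field generated by all K_b with b ⊆ c and a ⊈ b.

*Proof.* Suppose not. Then there are an integer polynomial f and reals r_j ∈ K_{c∖{i_j}}, with each i_j ∈ a, such that f(z, r) = 0 and f(Z, r) is not the zero polynomial in Z.

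Choose a P_a-name for z and P_{c∖{i_j}}-names for the r_j. Choose (p, q) ∈ G_a × G_{c∖a} forcing these two facts. In V, let M₀ be a countable elementary submodel of a large H_θ containing the forcings, the names and (p, q). By the ccc, G_a is generic over M₀.

The descending ω-sequences in M₀ ∩ P_{c∖a} that start at q form a Polish space coded in V. In V[G_a], comeager many of them generate a filter generic over M₀[G_a]. By the nonmeagerness assumption, one such sequence lies in V. Call its filter G′.

Now G_a × G′ is generic over M₀ and contains (p, q). It interprets the name for z as z. It interprets the name for r_j as a real r′_j, and r′_j ∈ K_{a∖{i_j}} ⊆ F_a because G′ ∈ V. So f(Z, r′) is a nonzero polynomial over F_a that vanishes at z, a contradiction. ∎

Both models in Theorem 3 are built over L from an infinite set A of mutually generic reals, which are Cohen reals in the first and Jensen reals in the second. We use the following known facts ([BSWY]; [KS, §§1–2]).

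- The reals of the model are the union of the fields K_a = ℝ ∩ L[a], for finite a ⊆ A.
- The canonical well-orderings <_a of the models L[a] are uniformly definable in the model.
- The finite products of the forcing are ccc, and the reals of L are nonmeager in each L[a].
- In the Jensen model, A is Π¹₂.

Let B_a be the set of x ∈ K_a that are transcendental over F_a({y ∈ K_a : y <_a x}). It is a transcendence basis of K_a over F_a. The set B = ⋃_a B_a belongs to the model. By induction on |a|, every K_a is algebraic over ℚ(B).

To prove independence, list any finitely many distinct finite subsets a₁, …, a_m of A in order of nondecreasing size. For l < n we have a_n ⊈ a_l. By Lemma 13, each B_{a_n} is algebraically independent over the field generated by the earlier sets B_{a_l}. Hence B is algebraically independent, and so it is a transcendence basis.

For the complexity bound, the relations "x ∈ L[a]" and "y <_a x" are Σ¹₂. So "x ∈ B_a" is the conjunction of a Σ¹₂ statement and a Π¹₂ statement. In the Jensen model, B is therefore Σ¹₃. Its complement is also Σ¹₃, since x ∉ B exactly when x is algebraic over finitely many members of B other than x. ∎
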